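\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\H}{\mathbf{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}

\title{Skew Mean Curvature Flow with Rough Random Initial Data}
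\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove short time existence and uniqueness of the skew mean curvature flow for almost every Gaussian normal graph over a closed surface in $\R^4$, provided the second fundamental form has $s>0$ derivatives. This is the whole range above the scaling exponent. In dimension $n$ the condition is $s>(n-2)/4$, which is half of the scaling exponent. No smallness of the curvature is assumed. The proof combines Gaussian concentration with a smoothing estimate for conditional expectations of the solution.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Si$ be a closed oriented manifold of dimension $n\ge2$. A family of immersions $F:[0,T]\times\Si\to\R^{n+2}$ moves by the \emph{skew mean curvature flow} (SMCF) if
\begin{equation}\label{e:smcf}
(\p_tF)^\perp=J\H .
\end{equation}
Here $\H$ is the trace of the second fundamental form $\A$, and $J$ is the positive rotation by $\pi/2$ in the normal planes. A smooth solution can be reparametrized so that $\p_tF=J\H$. The flow describes vortex membranes~\cite{Kh} and is the Hamiltonian flow of the volume~\cite{HV}. Its scaling preserves the $\dot H^{(n-2)/2}$ norm of $\A$.

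Song and Sun~\cite{SS} proved that every smooth closed oriented surface in $\R^4$ can be evolved for a time which depends only on its area and on two derivatives of $\A$ in $L^2$. Song~\cite{So} obtained existence in all dimensions with $[n/2]+1$ derivatives, and proved uniqueness. For submanifolds parametrized by $\R^n$, Huang and Tataru proved local well-posedness for $\A\in H^s$, $s>n/2$, first for small data~\cite{HT1} and then for large data~\cite{HT2}.

More is known for small perturbations of a plane. Shao, Zhang and Zhou~\cite{SZZ1} reached the critical Besov space for $n\ge3$. For surfaces, Zhang and Zhou~\cite{ZZ} proved a priori bounds for every $s>0$. Shao, Zhang and Zhou~\cite{SZZ2} then showed that well-posedness holds for $s\ge(\sqrt{89}-7)/10\approx0.243$ and fails below this value. On a closed manifold waves cannot escape to infinity. Even for the cubic Schr\"odinger equation, the Strichartz estimates of~\cite{BGT} on a general closed manifold require $s>(n-1)/2$.

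In this paper we show that for most closed surfaces any positive number of derivatives is enough. Fix a smooth immersion $F_*:\Si\to\R^{n+2}$ with normal bundle $\mathcal N$, and put $r_*=1/\max|\A_*|$. If $u$ is a $C^1$ section of $\mathcal N$ with $|u|<r_*$, then $F_u=F_*+u$ is an immersion. We call $u(t)$ a \emph{solution} if $|u|<r_*$ and $F_u$ satisfies \eqref{e:smcf}. Let $e_j$ be a real orthonormal basis of $L^2(\mathcal N)$ with $(1-\Delta)e_j=\la_j^2e_j$, and let $\omega_j$ be independent standard real Gaussian variables.

\begin{theorem}\label{t:surface}
Let $n=2$, $s>0$ and $u_0=\sum_jc_j\omega_je_j$, where $c_j=O(\la_j^{-3-s})$. Almost surely on the event $\{\norm{u_0}_{L^\infty}<r_*\}$, there are $T>0$ and a unique solution
\[u\in C([0,T];C^1)\cap L^2(0,T;C^2)\]
with $u(0)=u_0$. It is a limit of smooth solutions defined on $[0,T]$.
\end{theorem}

If $c_j=\la_j^{-3-s}$, then almost surely $u_0\in H^{2+s'}$ for all $s'<s$, and $u_0\notin H^{2+s}$. So the theorem covers exactly those $s$ for which the initial surface is of class $W^{2,2}$. It is a special case of the following quantitative result. Consider
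\begin{equation}\label{e:data}
u_0=f+\sum_jc_j\omega_je_j,\qquad \norm{f}_{H^{2+\sigma}}\le R,\qquad |c_j|\le R\la_j^{-2-s-n/2},
\end{equation}
with deterministic $f$ and $c_j$. Write $u_0^\La$ for the projection of $u_0$ to the modes $\la_j\le\La$.

\begin{theorem}\label{t:main}
Let $n\ge2$, $s>\frac{n-2}4$, $\sigma>\frac{n-1}2$, $0<r<r_*$ and $R\ge1$. Fix
\[0<\al<\min\Big\{\frac12,\ s-\frac{n-2}4,\ \sigma-\frac{n-1}2\Big\},\qquad m=2+\frac{n-2}4+\al .\]
There are $c,T_0>0$, depending only on $F_*$ and these numbers, with the following property. For data \eqref{e:data} and $0<T\le T_0$ there is an event of probability at least $1-\exp(-T^{-c})$ on which the conditions
\begin{equation}\label{e:size}
\norm{u_0}_{L^\infty}\le r,\qquad \norm{u_0}_{W^{m,4}}\le R
\end{equation}
imply the following.
\begin{enumerate}
\item There is a solution $u\in C([0,T];W^{m,4})\cap L^2(0,T;C^{2+\al})$ with $u(0)=u_0$. It is unique in $C([0,T];C^1)\cap L^2(0,T;C^2)$.
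\item For all large dyadic $\La$, the smooth solutions with initial values $u_0^\La$ exist on $[0,T]$. They converge to $u$ in the first space in \textup{(1)}.
\item If $u_0$ is smooth, then $u$ is smooth.
\end{enumerate}
In particular, \textup{(1)--(3)} hold for some $T>0$ almost surely on $\{\norm{u_0}_{L^\infty}<r_*\}$.
\end{theorem}

\begin{remark}
The choice $c_j=0$ is allowed, and then there is no exceptional set. For $n=2$ and $\sigma=2$ this case, together with the compactness theorem of~\cite{SS}, gives the lifespan bound of Song and Sun. On the other hand, every $h\in H^{2+s}$ yields admissible coefficients: let $c_j^2$ be the average of $\ip{h,e_i}^2$ over the dyadic block of eigenvalues containing $\la_j$.
\end{remark}

\begin{remark}
For $n\ge3$ the theorem includes data below the scaling exponent. We do not know whether $(n-2)/4$ is optimal in these dimensions. We also do not decide whether exceptional data occur on closed surfaces. Near a plane, well-posedness for all data fails for small $s>0$ by~\cite{SZZ2}.
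\end{remark}

The use of random data goes back to Bourgain~\cite{Bo} and Burq--Tzvetkov~\cite{BT}. Conditioning on low frequencies is due to Bringmann~\cite{Br} and Deng--Nahmod--Yue~\cite{DNY}. A semilinear analogue of Theorem~\ref{t:surface}, for the cubic equation on the round sphere, was proved in~\cite{BCST}. Our equation is quasilinear and its metric changes in time, so there is no fixed spectrum in which to count resonances.

We argue as follows. As long as $\int\norm{u}_{C^2}^2dt$ is bounded, the solution is an $L^2$-Lipschitz function of its data. This is the midpoint estimate of~\cite{SZZ2}, adapted to a curved reference manifold. Condition on the frequencies of the data slightly below $\nu$. By Gaussian concentration, the part of $\n^2u$ at frequency $\nu$ differs from its conditional mean by about $\nu^{-s}$ in $L^\infty$. The main point is to estimate the mean, which does not vanish because the equation has quadratic terms. We show that it has size roughly $\nu^{-2s-1/2}$ in $L^2$, apart from the contribution of $f$. A Strichartz estimate, which loses $(n-1)/2$ derivatives, then closes the argument when $2s+\frac12>\frac{n-1}2$. The extra half derivative comes from restricting the second and third moments of the solution to the diagonal. Euclidean estimates of this kind appear in~\cite{KM,CHP}.

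Section~\ref{s:pre} derives the equation of a normal graph and the Lipschitz estimate. Section~\ref{s:lin} contains the dispersive estimates, which are deterministic. In Section~\ref{s:ex} we estimate the conditional means and prove Theorem~\ref{t:main}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}

Frequencies $\kappa,\la,\mu,\nu,\La$ range over $1,2,4,\dots$. Let $S_\la$ be a smooth cutoff in $(1-\Delta)^{1/2}/\la$ which equals one on $[0,1]$ and vanishes on $[2,\infty)$. Put $P_1=S_1$ and $P_\la=S_\la-S_{\la/2}$. We use the standard Littlewood--Paley theory for these operators (see~\cite{BGT}), in particular
\[\norm{\n^jS_\la h}_{L^q}\lesssim\la^{j+n/p-n/q}\norm h_{L^p}\quad(p\le q),\qquad \sum_{\la_j\le\la}|e_j(x)|^2\lesssim\la^n .\]
The spaces $H^k_N$ and $C^k_N$ are $H^k$ and $C^k$ with $\n$ replaced by $N^{-1}\n$ in the norm, and $H_N^{-k}$ is the dual of $H^k_N$. In a mixed norm such as $L^2L^\infty$, the first variable is $t\in[0,\tau]$, where $\tau\le1$. Contractions of tensors, which may involve $J$, are denoted by $*$. We set
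\[\norm{h}_\nu=\nu^{2+\al}\norm h_{L^2L^\infty}+\nu^m\norm h_{L^\infty L^4},\qquad [u]_\tau=\sup_\nu\norm{P_\nu u}_\nu .\]
Since $m-\frac n4=\frac32+\al$, we have $\norm{P_\nu u}_{L^\infty L^\infty}\lesssim\nu^{-3/2-\al}[u]_\tau$. Thus $[u]_\tau$ controls $u$ in $L^\infty C^{3/2}\cap L^2C^2$.

For a section $\gamma(x,y)$ over $\Si\times\Si$, let $\Tr\gamma(x)=\gamma(x,x)$. For $N\ge2$,
\begin{equation}\label{e:trace}
\norm{\Tr\gamma}_{L^2}\lesssim N^{n/2-1}\log N\,\norm{\gamma}_{H^1\otimes H^n_N}.
\end{equation}
To see this, take the supremum in $x$ for the part with $x$-frequency at most $N$, and the supremum in $y$ for the rest.

\subsection{The equation of a normal graph}

Let $F(t)$ be any smooth family of immersions whose velocity $W=\p_tF$ is normal. For a normal field $w$, let $\A_w=\ip{\A,w}$ be the shape operator, $B=I-\A_w$ and $p=\n w$.

\begin{lemma}\label{l:graph}
Suppose $\vartheta:=|\A||w|+|p|^2\le\frac12$. Then $F+w$ satisfies \eqref{e:smcf} at a given time if and only if
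\begin{equation}\label{e:w}
\n_tw=J\Delta w+J\ip{\A_{ij},w}\A^{ij}+(J\H-W)+\dv(Q^1+R^1)+Q^0+R^0 .
\end{equation}
Here
\begin{align*}
Q^1&=\A*w*p+p*p*p,& Q^0&=\A*p*p+\n\A*w*p+\n W*w*p,\\
|R^1|&\lesssim\vartheta^2|p|,& |R^0|&\lesssim|\A|^3|w|^2+\vartheta|p|\big(|\A||p|+(|\n\A|+|\n W|)|w|\big).
\end{align*}
\end{lemma}

\begin{proof}
Put $\tilde F=F+w$ and $X=\ip{w,\n^kW}\p_k$. Then
\[\p_i\tilde F=dF(B\p_i)+\n_iw,\qquad \p_t\tilde F=W+\n_tw-dF(X).\]
So $\p_t\tilde F$ equals $V=W+\n_tw+\n_{B^{-1}X}w$ modulo vectors tangent to $\tilde F$. The volume form of $\tilde F$ is $d\tilde\mu=\mathcal A\det B\,d\mu$, where $\mathcal A=\det(I+(pB^{-1})^TpB^{-1})^{1/2}$.

Let $\xi$ be normal to $F$. Evaluating $\det(\p_1\tilde F,\dots,\p_n\tilde F,\p_t\tilde F,\xi)$ in two ways gives
\[\ip{\tilde J(\p_t\tilde F)^\perp,\xi}\,d\tilde\mu=\ip{JV,\xi}\det B\,d\mu .\]
The normal planes of $F$ are transverse to $\tilde F$. Hence \eqref{e:smcf} says that for every $\xi$ the integral of this expression is the first variation of the volume of $\tilde F$ in the direction $\xi$. That is,
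\begin{equation}\label{e:exact}
JV=-\mathcal A\tr(B^{-1}\A)+\p_w\mathcal A-\dv\p_p\mathcal A-\p_p\mathcal A\cdot\n\log\det B .
\end{equation}
Now use $\n J=0$, $\n\log\det B=-\tr(B^{-1}\n\A_w)$, and the expansions
\begin{align*}
\mathcal A&=1+\tfrac12|p|^2+O(\vartheta|p|^2),& \tr(B^{-1}\A)&=\H+\ip{\A_{ij},w}\A^{ij}+O(|\A|^3|w|^2),\\
\p_w\mathcal A&=\A*p*p+O(\vartheta|\A||p|^2),& \p_p\mathcal A&=p+\A*w*p+p*p*p+O(\vartheta^2|p|).\qedhere
\end{align*}
\end{proof}

Formula \eqref{e:exact} requires only $B>0$. With $F=F_*$ and $W=0$, it shows that solutions are characterized by an equation
\begin{equation}\label{e:u}
\p_tu=\F(u):=\dv a_1(x,u,\n u)+a_0(x,u,\n u),
\end{equation}
where $a_0,a_1$ are smooth for $|u|<r_*$. For a section $b$ with $|b|<r_*$, we write $\pi_b$ for the orthogonal projection from $\mathcal N$ to the normal bundle of $F_b$. It is an isomorphism and depends smoothly on $(x,b,\n b)$.

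\subsection{Stability and continuation}

The next lemma and its proof correspond to~\cite[Lemmas 4.2 and 4.4]{SZZ2}, where the reference surface is a plane.

\begin{lemma}\label{l:lip}
Let $u^\pm\in C([0,\tau];C^1)\cap L^2C^2$ be solutions with $|u^\pm|\le r'<r_*$ and with norms at most $M$. Then
\[\norm{u^+-u^-}_{L^\infty L^2}\le C(M,r')\norm{u^+(0)-u^-(0)}_{L^2}.\]
\end{lemma}

\begin{proof}
Let $\mathcal E(b,v)=\int|\pi_bv|^2d\mu_b$, where $d\mu_b$ is the volume form of $F_b$. It is comparable to $\norm v_{L^2}^2$. We claim that
\begin{equation}\label{e:mass}
\big|d\mathcal E(b,v)\big(\F(b),\F'(b)v\big)\big|\lesssim(1+\norm b_{C^2})^2\norm v_{L^2}^2 .
\end{equation}
For smooth $b,v$, the sections $b+\ep v+t\F(b+\ep v)$ solve \eqref{e:u} at $t=0$. Write the corresponding immersions as normal graphs $w_\ep$ over the family with $\ep=0$, parametrized with normal velocity. Differentiate \eqref{e:w} at $\ep=0$. At $t=0$ the field $w=\p_\ep w_\ep$ equals $\pi_bv$ and satisfies
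\begin{equation}\label{e:lin}
\n_tw=J\Delta w+J\ip{\A_{ij},w}\A^{ij}.
\end{equation}
At that time $d\mu$ is stationary. Since $J\Delta$ is skew-adjoint, \eqref{e:mass} follows.

Now take $b=\frac12(u^++u^-)$ and $v=u^+-u^-$. Put $z=|v|+|\n v|$ and $K=1+\norm{u^+}_{C^2}+\norm{u^-}_{C^2}$. As $\F$ is affine in the second derivatives, Taylor's formula at the midpoint gives the pointwise bounds
\[\p_tb=\F(b)+O(Kz),\qquad \p_tv=\F'(b)v+O(Kz^2).\]
Integration by parts shows that $|\p_b\mathcal E(b,v)h|\lesssim\int|h|(K|v|^2+|v|z)$. Therefore
\[\Big|\frac d{dt}\mathcal E(b,v)\Big|\lesssim K^2\norm v_{L^2}^2+K\norm v_{L^2}\norm z_{L^4}^2\lesssim K^2\norm v_{L^2}^2,\]
because $\norm z_{L^4}^2\lesssim\norm v_{L^2}\norm v_{C^2}$. After the integration by parts, all terms involve only $\p_tu^\pm$ and two space derivatives of $u^\pm$. So the computation holds at the stated regularity by mollification, and Gronwall's inequality applies.
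\end{proof}

\begin{lemma}\label{l:cont}
Consider smooth solutions on $[0,\tau]$, $0\le\tau\le1$, which obey the bounds of Lemma~\ref{l:lip} and whose initial values lie in a bounded subset of $C^\infty$. They extend to $[0,\tau+\tau_1]$ and are bounded there in $C^\infty$. The bounds and $\tau_1>0$ do not depend on $\tau$ or on the solution.
\end{lemma}

\begin{proof}
By~\cite[Theorem 1.1]{So}, a smooth closed initial submanifold has a unique smooth flow. Its lifespan, and the norms of $\n^l\A$ during that time, are controlled by the initial volume and the initial norms of $\A$ and its derivatives. In the normal parametrization,
\[\p_tg=-2\ip{J\H,\A},\qquad \frac d{dt}\int|\n^l\A|^2d\mu\le C_l\max|\A|^2\int|\n^l\A|^2d\mu ,\]
see~\cite[Section 4.2]{SS} and~\cite[Section 2.3]{So}. Since $\int\max|\A|^2dt$ is bounded, the metrics stay equivalent and all these integrals stay bounded. The Sobolev and Kato inequalities then bound every $\n^l\A$ pointwise. The graphs are uniformly transverse to the fibers of $\mathcal N$, so all derivatives of $u$ are bounded. Apply the existence theorem at time $\tau$.
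\end{proof}

\section{Estimates of the Linearized Flow}\label{s:lin}

\subsection{Estimates for a model operator}

For $q=(y,\zeta)\in\R^{2n}$ let $\varphi_q(x)=e^{i\zeta\cdot(x-y)-|x-y|^2/2}$. We use the following theorem of Tataru and Koch--Tataru; see~\cite{KT} and~\cite[Theorem 1]{MMT}. Let $a(x,\xi)$ be real, with $|\p^ja|\le C_j$ for all $j\ge2$. Let $a^w$ be its Weyl quantization and $\Xi$ its Hamilton flow at time one. Then $\Xi$ is bi-Lipschitz, and for every $j$,
\begin{equation}\label{e:KT}
|\ip{e^{-ia^w}\varphi_q,\varphi_p}|\lesssim_j(1+|p-\Xi(q)|)^{-j},
\end{equation}
with constants depending only on $n$ and the $C_j$.

\begin{lemma}\label{l:model}
Let $N\ge2$, $L\le1$, and let $a=|\xi|^2+a'(x,\xi)$ be real, with $a'\in C_c^\infty(\R^{2n})$. Suppose that for $N^{-2}\le t\le L$ the function $t\,a'(\sqrt t\,x,\xi/\sqrt t)$ has its derivatives of order $j\ge2$ bounded by $C_j$, where $C_2$ is sufficiently small. Let $V_i(t)=\chi_i(D/N)e^{-ita^w}$ with $\chi_1,\chi_2\in C_c^\infty$. Then on the interval $[0,L]$,
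\begin{gather*}
\norm{V_1\varphi}_{L^2L^\infty}\lesssim N^{n/2-1}\log N\,\norm\varphi_{L^2},\\
\norm{\n\Tr(V_1\otimes V_2)\gamma}_{L^2L^2}+\norm{\n\Tr(V_1\otimes\overline{V_2})\gamma}_{L^2L^2}\lesssim N^{n/2}\log N\,\norm\gamma_{L^2(\R^{2n})}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $k_i(t;x,y)$ be the kernel of $V_i(t)\chi_i(D/N)^*$. For $V_1\otimes V_2$ we absorb the gradient in the multipliers, at the cost of a factor $N$. By $TT^*$ and Young's inequality in time, it suffices to prove for $|t|\le L$ that
\begin{equation}\label{e:kernels}
\sup|k_1|+\norm{k_1k_2}_{\rm op}\lesssim\min(N^n,|t|^{-n/2}),\qquad
\norm{\p_x\p_y(k_1\overline{k_2})}_{\rm op}\lesssim N^n\min(N^2,|t|^{-1}).
\end{equation}
Here the products are pointwise, and $\norm\cdot_{\rm op}$ is the norm of the integral operator on $L^2(\R^n)$. The first bound in each minimum follows from unitarity and Bernstein's inequality. For the second we may assume $t\ge N^{-2}$. The inequalities are scale invariant, so we rescale to $t=1$ and write $N\ge1$ for $N\sqrt t$.

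The differential of $\Xi$ is within $O(C_2)$ of that of $(y,\zeta)\mapsto(y+2\zeta,\zeta)$. So for each $(x_0,y_0)$ there are unique $\xi_0,\zeta_0$ with $\Xi(y_0,\zeta_0)=(x_0,\xi_0)$. Both differ from $(x_0-y_0)/2$ by functions with Lipschitz constant $O(C_2)$. Moreover, for $p=(x',\xi)$ and $q=(y',\zeta)$,
\[|\xi-\xi_0|+|\zeta-\zeta_0|\lesssim|x'-x_0|+|y'-y_0|+|p-\Xi(q)| .\]
The matrix of $\chi_i(D/N)$ in the system $\varphi_q$ is $O((1+|p-q|+|\zeta|/N)^{-j})$. Thus the operator with kernel $k_i$ satisfies \eqref{e:KT} with an additional factor $(1+|\zeta|/N)^{-j}$. Write $k_i$ as the integral of its matrix against $\varphi_p(x)\overline{\varphi_q(y)}$ and differentiate. For $(x,y)$ within bounded distance of $(x_0,y_0)$, and for all $j,l$, we obtain
\begin{equation}\label{e:local}
\big|\p^l_{x,y}\big(e^{-i(\xi_0\cdot x-\zeta_0\cdot y)}k_i(x,y)\big)\big|\lesssim(1+|\zeta_0|/N)^{-j}.
\end{equation}
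In particular $|k_1|\lesssim1$. In $k_1\overline{k_2}$ the phases cancel. Since $\zeta_0$ is bi-Lipschitz in each of $x_0,y_0$, Schur's test gives $\norm{\p_x\p_y(k_1\overline{k_2})}_{\rm op}\lesssim N^n$.

For $k_1k_2$, use a partition of unity centered at the points $(x_0,y_0)\in\mathbb Z^{2n}$. Let $\psi_{x_0}$ be the translates of a fixed wider cutoff. By \eqref{e:local},
\[\Big|\iint k_1k_2\,h_1(x)h_2(y)\Big|\lesssim\sum_{x_0,y_0}\norm{(1+|D+2\xi_0|)^{-n}\psi_{x_0}h_1}_{L^2}\norm{(1+|D-2\zeta_0|)^{-n}\psi_{y_0}h_2}_{L^2}.\]
For fixed $x_0$ the points $\xi_0$ are uniformly separated, and so are the points $\zeta_0$ for fixed $y_0$. By Cauchy--Schwarz the sum is $O(\norm{h_1}_{L^2}\norm{h_2}_{L^2})$. This proves \eqref{e:kernels}.
\end{proof}

\subsection{Estimates on a moving background}

Let $N$ be large. A smooth section $b(t)$, $0\le t\le\tau$, is an \emph{$N$-background} if $|b|\le r'<r_*$, $\norm b_{L^\infty C^{3/2}}\lesssim1$, and there is a continuous function $K(t)$ with
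\[|\n^{j+2}b|+|\n^j\p_tb|\lesssim_jN^jK\quad(j\ge0),\qquad 1\le K\lesssim N^{1/2},\qquad \int_0^\tau K^2dt\lesssim1 .\]
It need not be a solution. It remains a background if $N$ is increased. The second fundamental form and the normal velocity $W=\pi_b\p_tb$ of $F_b$ satisfy
\begin{equation}\label{e:AW}
|\n^j\A|+|\n^jW|\lesssim_jN^jK .
\end{equation}
Consider \eqref{e:lin} on $F_b$, with $\n_t$ taken along the normal trajectories. Let $U(t,t')$ be its propagator, transferred to sections of $\mathcal N$ by $\pi_b$. Write $\mathcal D_N\varphi=(\varphi,N^{-1}\n\varphi)$.

The next proof uses short time intervals as in~\cite{BGT}, and the usual regularization of $C^2$ coefficients as in~\cite{ST}.

\begin{theorem}\label{t:linear}
For every $j\in\mathbb Z$ the operators $U(t,t')$ are uniformly bounded on $H^j_N$. For every $\ep>0$ there is $k$ such that
\begin{equation}\label{e:str}
\norm{U(\cdot,t')\varphi}_{L^2L^\infty}\lesssim N^{(n-1)/2+\ep}\norm\varphi_{H^k_N}.
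\end{equation}
Moreover, $[0,\tau]$ can be divided into $O(N^{1+\ep})$ intervals $I$ of length at most $1/N$, with left endpoints $t_I$, such that
\begin{equation}\label{e:two}
\big\Vert\Tr\big(\mathcal D_NU(t,t_I)\otimes\mathcal D_NU(t,t_I)\big)\gamma\big\Vert_{L^2(I;H^1)}\lesssim N^{n/2+\ep}\norm\gamma_{H^k_N(\Si\times\Si)}.
\end{equation}
\end{theorem}

\begin{proof}
Parametrize $F_b$ with normal velocity. The $H^j_N$ norms defined by $F_b$ and by $F_*$ are uniformly equivalent under $\pi_b$. We have $\p_tg=-2\ip{W,\A}$. The spatial curvatures of the tangent and normal bundles have the form $\A*\A$, and the mixed curvature of the normal bundle has the form $\A*\n W$. Hence a solution of \eqref{e:lin} satisfies
\[|(\n_t-J\Delta)\n^jw|\lesssim K^2\sum_{i\le j}N^{j-i}|\n^iw| .\]
Gronwall's inequality gives the first assertion for $j\ge0$. The adjoint equation has the same structure, which gives it for $j<0$.

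It is enough to prove the remaining assertions with $C\ep$ in place of $\ep$, for small $\ep$. Cut $[0,\tau]$ at the times where $\int_0^tK^2$ is a multiple of $N^{-1-2\ep}$. On one interval $I$, let $K_I=K(t_*)$ be the minimum of $K$, and set
\[\ell=N^{-\ep}K_I^{-1},\qquad N_1=N^{1+\ep},\qquad L=\ell/N_1\ge|I| .\]

\emph{Step 1: coordinates.} At time $t_*$ we have $|\A|\lesssim K_I$. So the curvature is $O(K_I^2)$ and the injectivity radius is $\gtrsim K_I^{-1}$. By~\cite{JK}, there are harmonic coordinates on balls of radius comparable to $K_I^{-1}$, with $g_{ij}(0)=\delta_{ij}$ and with uniform $C^{1,1/2}$ bounds on $g$ at that scale. Schauder estimates for $\Delta g_{ij}=-2\,{\rm Ric}_{ij}+O(|\p g|^2)$, together with \eqref{e:AW}, give
\[|\p^{j+1}g|\lesssim_jK_IN^j,\qquad |\p^2g|\lesssim K_I^2N^\ep .\]
Projecting a constant vector and normalizing it gives a unit normal field $e$ with $|\n^{j+1}e|\lesssim K_IN^j$. Keep the coordinates fixed during $I$, and extend $e$ by $\n_te=0$. Since $\int_IK^2\le1/N$, the metric changes by $O(1/N)$ and the connection form by $O(1)$, with a further factor $N$ for each derivative. In the frame $e,Je$ we regard $w$ as a complex function.

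Cover $\Si$ by such coordinate balls of radius $\ell$, so that the enlarged balls $\mathbf B$ of radius $4\ell$ have bounded overlap. Let $\psi,\tilde\psi$ be cutoffs at scale $\ell$ supported in $\mathbf B$, with $\psi=1$ on the small ball and $\tilde\psi=1$ on the support of $\psi$.

\emph{Step 2: the model operator.} The functions $h_0^{ij}=\tilde\psi\,(g^{ij}(t_*)-\delta^{ij})$ satisfy $|\p^jh_0|\lesssim N^{-\ep}\ell^{-j}$ for $j\le2$. Let $h$ be the convolution of $h_0$ with an even mollifier at scale $\sqrt L$. It obeys the same bounds, and
\[|h-h_0|\lesssim L\ell^{-2}=L^{-1}N_1^{-2},\qquad |\p^jh|\lesssim N^{-\ep}\ell^{-2}L^{-(j-2)/2}\quad(j\ge2).\]
Put $a=|\xi|^2+h^{ij}(x)\xi_i\xi_j\chi(\xi/N_1)$, where $\chi\in C_c^\infty$ is real and equals one near the origin. For $N_1^{-2}\le t\le L$, the derivative $\p_x^j\p_\xi^l$ of the rescaled perturbation is bounded by a constant times
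\[t^{j/2}\sup|\p^jh|\,(N_1\sqrt t)^{2-l}.\]
This is $O(N^{-\ep})$ when $j+l\ge2$, because $tN_1\le\ell$. So Lemma~\ref{l:model} applies with the parameters $N_1$ and $L$.

For $k$ large we claim that
\begin{equation}\label{e:error}
\norm{(\p_t+ia^w)(\psi w)}_{L^2}\lesssim(L^{-1}+K^2)\norm w_{H^k_N(\mathbf B)}\qquad(t\in I).
\end{equation}
The potential in \eqref{e:lin} contributes $K^2$. The other errors are as follows, and each is $O(L^{-1})$. The connections contribute $K_IN$, the cutoff $\psi$ contributes $N/\ell$, and the change of $g$ during $I$ contributes $N$. Replacing $h_0$ by $h$ costs $L^{-1}$. Inserting $\chi(D/N_1)$ costs $N^{2-\ep(k-2)}$. Passing to the Weyl quantization costs $N_1/\ell$ by the Calder\'on--Vaillancourt theorem, since $|\p^{j+1}h|\lesssim\ell^{-1}N_1^j$. This proves \eqref{e:error}. Note that $\int_I(L^{-1}+K^2)\,dt\lesssim1$.

\emph{Step 3: summation.} For large $k$, the part $(1-\chi(D/N_1))\psi w$ is smaller than any prescribed power of $1/N$ times $\norm w_{H_N^k(\mathbf B)}$. To the other part we apply Duhamel's formula, \eqref{e:error} and Lemma~\ref{l:model}. Summing the squares over the balls gives
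\[\norm w_{L^2(I;L^\infty)}\lesssim N^{n/2-1+C\ep}\norm w_{L^\infty H^k_N}.\]
Summing the squares over $I$ gives \eqref{e:str}.

The section $(U\otimes U)\gamma$ is bounded in $H^k_N(\Si\times\Si)$. In the frame $e,Je$, its four real components form two complex functions, which transform like $w(x)w(y)$ and $w(x)\overline{w(y)}$. Multiply them by $\psi(x)\psi(y)$ and use the bounds of Step 2 in each variable. They solve the two model equations of Lemma~\ref{l:model} with errors as in \eqref{e:error}.

The components of $\mathcal D_N\pi_b^{-1}w$ are real linear combinations of the components of $w$ and $N^{-1}\p w$. The coefficients are bounded, and their gradients are $O(K_I+K)=O(N^{1/2})$. In \eqref{e:two}, the terms in which the outer derivative is absent or falls on a coefficient are therefore bounded by a constant times
\[N^{1/2}|I|^{1/2}N^{n/2}\norm\gamma_{H^k_N},\]
by the Sobolev inequality in one variable. The other terms are estimated by Lemma~\ref{l:model} and Duhamel's formula as before. Summing over the balls proves \eqref{e:two}.
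\end{proof}

\subsection{Comparison with a background}

The equation for $v=u-b$ obtained from \eqref{e:u} contains terms $\n v*\n^2v$, which are too large for our purpose. They disappear when $F_u$ is written as a normal graph over $F_b$. Put $z(v)=(Nv,\n v)$. Let $\Q(v)$ be the result of substituting $(\pi_bv,\pi_b\n v)$ for $(w,p)$ in $\pi_b^{-1}(\dv Q^1+Q^0)$. In terms of the fixed connection,
\begin{equation}\label{e:Q}
\Q(v)=(q_2z^2+Nq_3z^3)+N^{-1}\dv(q_2'z^2+Nq_3'z^3).
\end{equation}
Here $z^2,z^3$ are pointwise tensor powers of $z=z(v)$. The coefficients depend only on $b$, and
\[|\n^j(q_2,q_2')|\lesssim N^jK,\qquad |\n^j(q_3,q_3')|\lesssim N^j .\]
Moving the derivative off $v-v'$ shows that
\begin{equation}\label{e:Qlip}
\norm{\Q(v)-\Q(v')}_{H^{-2}_N}\lesssim(K+\Theta)\Theta\norm{v-v'}_{L^2},\qquad\Theta=N^2(\norm v_{C^2_N}+\norm{v'}_{C^2_N}).
\end{equation}
Indeed, the difference of either polynomial has the form $h\,z(v-v')$ with $N|h|+|\n h|\lesssim(K+\Theta)\Theta$.

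\begin{lemma}\label{l:compare}
Let $b$ be an $N$-background, and let $u$ be a smooth solution with $|u|\le r'$ and $[u]_\tau\lesssim1$. Suppose that $0\le\ep\le\al$ and that $v=u-b$ satisfies
\begin{equation}\label{e:v}
N^{2+\al}\norm v_{L^2C^2_N}+N^{3/2+\al}\norm v_{L^\infty C^1_N}+N^{m-1}\norm{z(v)}_{L^\infty L^4}\lesssim N^\ep .
\end{equation}
Then there are $\tilde v$ and $\mathcal R$ such that, for all $t_0,t\in[0,\tau]$,
\begin{equation}\label{e:duhamel}
\tilde v(t)=U(t,t_0)\tilde v(t_0)+\int_{t_0}^tU(t,t')\big(h_b+\Q(v)+\mathcal R\big)(t')\,dt' .
\end{equation}
Here $h_b=\pi_b^{-1}(J\H-W)$ depends only on $b$ and is bounded in $L^1H^j_N$ for every $j$. Moreover,
\begin{equation}\label{e:rem}
\norm{\tilde v-v}_{L^\infty L^2}+\norm{\mathcal R}_{L^1H^{-1}_N}\lesssim N^{1-2m+2\ep},\qquad \norm{\Q(v)}_{L^2H^{-1}_N}\lesssim N^{2-2m+2\ep}.
\end{equation}
\end{lemma}

\begin{proof}
Both immersions are bounded in $C^{3/2}$, their difference is $O(N^{-1/2})$ in $C^1$, and $K|v|\lesssim N^{-1}$. By the inverse function theorem, near each $y\in\Si$ there is a unique $\phi(y)$ such that
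\[w(y)=F_u(\phi(y))-F_b(y)\]
is normal to $F_b$ at $y$. Also $|w(y)|+d(y,\phi(y))\lesssim|v(y)|$. The identity $dF_u\,d\phi=dF_b\,B+\n w$ shows that $\phi$ is $C^1$-close to the identity. So it is a uniformly bi-Lipschitz diffeomorphism, and $w$ solves \eqref{e:w}. We put $\tilde v=\pi_b^{-1}w$.

Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|z(v)|$, and set
\[z^*=\mathcal M+\mathcal M\circ\phi,\qquad \tilde K=K+\norm u_{C^2}+N\norm{z^*}_{L^\infty}.\]
By \eqref{e:v}, we have $z^*\lesssim1$, $\norm{z^*}_{L^\infty L^4}\lesssim N^{1-m+\ep}$ and $\int\tilde K^2dt\lesssim1$.

Project $w=v\circ\phi+F_b\circ\phi-F_b$ to the normal plane at $y$. The standard pointwise inequality for maximal functions gives $|v(\phi(y))-v(y)|\lesssim d(y,\phi(y))z^*(y)$. Hence
\[|w-\pi_bv|\lesssim|v|z^*+K|v|^2\lesssim N^{-1}(z^*)^2 .\]
This proves the bound for $\tilde v-v$.

Next, $\n w\,B^{-1}$ is the slope of the tangent plane of $F_u$ at $\phi(y)$ over the tangent plane of $F_b$ at $y$. Comparison with the tangent plane of $F_b$ at $\phi(y)$ gives $|\n w|\lesssim z^*$. The tangent plane of $F_u$ at $y$ has slope $\pi_b\n v+O(|v|+|\n v|^2)$, and it differs from the one at $\phi(y)$ by $O(\tilde K|v|)$. Therefore
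\[|(Nw,\n w)|\lesssim z^*,\qquad |(Nw,\n w)-\pi_bz(v)|+\vartheta\lesssim N^{-1}\tilde Kz^* .\]
By Lemma~\ref{l:graph} and \eqref{e:AW}, we get $N|R^1|+|R^0|\lesssim N^{-1}\tilde K^2(z^*)^2$. Substituting $(\pi_bv,\pi_b\n v)$ for $(w,p)$ in $NQ^1$ and $Q^0$ causes an error of the same size. These terms make up $\mathcal R$. Finally, both polynomials in \eqref{e:Q} are $O(\tilde K(z^*)^2)$. Integration gives \eqref{e:rem}.
\end{proof}

\section{Short Time Existence of SMCF}\label{s:ex}

Fix $\eta>0$ with
\[2\eta<\min\Big\{\al,\ s-\frac{n-2}4-\al,\ \sigma-\frac{n-1}2-\al\Big\},\qquad\text{and put}\quad\beta_*=\frac{n+3}2+\al+\eta .\]
Then
\begin{equation}\label{e:exp}
|c_j|\le R\la_j^{-m-2\eta-n/2},\qquad \min\{2m-\tfrac32,\ 2+\sigma\}>\beta_*+\eta .
\end{equation}
We write $X\lessapprox Y$ for $X\lesssim\la^{C\delta}Y$, where $\la$ is the largest frequency in the formula and $C$ depends only on $n$. The number $\delta>0$ is fixed so small that $C\delta<\eta$ for each of the finitely many such $C$ below.

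Choose $r<r_1<r_2<r_*$. Choose $R_1$ so that \eqref{e:size} implies $\sup_\nu\nu^m\norm{P_\nu u_0}_{L^4}\le R_1-1$, and put $M=R_1+2$. A large dyadic number $\nu_0$ will be chosen last. Implicit constants may depend on $M$ and $\delta$, but not on $\nu_0,\La,\tau$ or $\omega$.

\subsection{The exceptional set}

Let $\mathscr D_t$, $0\le t\le1$, be the set of smooth initial values which have a smooth solution on $[0,t]$ with
\begin{equation}\label{e:boot}
|u|\le r_2,\qquad [u]_t\le M .
\end{equation}
By Lemma~\ref{l:lip}, the map $u(0)\mapsto u(t)$ is Lipschitz on $\mathscr D_t$ for the $L^2$ norm. Kirszbraun's theorem, followed by projection to a ball, extends it to a bounded Lipschitz map $\Phi_t:L^2\to L^2$. The constants do not depend on $t$.

Let $\B_\la$ be generated by the $\omega_j$ with $\la_j\le\la$. Let $\E_\la$ and $\Pb_\la$ denote integration in the remaining variables. We use two standard facts about a Lipschitz function $h$ of independent standard Gaussian variables~\cite{Le}:
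\begin{equation}\label{e:gauss}
{\rm Var}\,h\le\E|\n h|^2,\qquad \Pb\big(|h-\E h|>x\,{\rm Lip}(h)\big)\le2e^{-x^2/2}.
\end{equation}
For $\mu\ge2$, let $G_\mu\in\B_{\mu^n}$ be the event that
\begin{gather}
\Big\Vert\sum_{\mu<\la_j\le2\mu}c_j\omega_je_j\Big\Vert_{L^\infty}\le\mu^{-m-\eta},\label{e:shell}\\
\norm{P_\kappa(1-\E_\mu)\Phi_t(u_0^\La)}_{L^\infty}\le(\kappa/\mu)^{n/2}\mu^{-m-2\eta+\delta}\label{e:event}
\end{gather}
for all $\kappa\le\mu^2$, $\La\le\mu^n$ and $t\in\mu^{-2n}\mathbb Z\cap[0,1]$. By \eqref{e:exp} and Bernstein's inequality, $P_\kappa\Phi_t(u_0^\La)(x)$ has Lipschitz constant $O((\kappa/\mu)^{n/2}\mu^{-m-2\eta})$ in the variables with $\la_j>\mu$. The sum in \eqref{e:shell} has pointwise variance $O(\mu^{-2m-4\eta})$. It suffices to test both bounds, with half the right side, on a net of $\mu^{O(1)}$ points. So \eqref{e:gauss} gives $\Pb(G_\mu^c)\lesssim\exp(-\mu^\delta)$.

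We need an event which also has large conditional probability at each of its points. Put $\ep_\mu=\exp(-\mu^{\delta/2})$. Define, by downward induction on $\la$,
\[G_{\mu,\mu^n}=G_\mu,\qquad G_{\mu,\la}=\{\Pb_\la(G_{\mu,2\la}^c)\le\ep_\mu\}\in\B_\la,\qquad G_\mu'=\bigcap_{\la\le\mu^n}G_{\mu,\la}.\]
There are $O(\log\mu)$ steps. By Markov's inequality, each multiplies the probability of the complement by at most $\ep_\mu^{-1}$. Thus $G=\bigcap_{\mu\ge\nu_0}G'_\mu$ satisfies
\begin{equation}\label{e:prob}
\Pb(G^c)\lesssim\exp(-\nu_0^{\delta/2}).
\end{equation}
On $G'_\mu$ we have $\Pb_\la((G_\mu')^c)=0$ if $\la\ge\mu^n$. For smaller $\la$ we have, on $G_\mu'$,
\[\Pb_\la((G_\mu')^c)\le\sum_{\la\le\kappa<\mu^n}\Pb_\la(G_{\mu,\kappa}\setminus G_{\mu,2\kappa})\lesssim\ep_\mu\log\mu .\]
Now set
\[\Om=G\cap\big\{\norm{u_0^{\nu_0}}_{L^\infty}\le r_1,\ \sup_\nu\nu^m\norm{P_\nu u_0^{\nu_0}}_{L^4}\le R_1\big\}.\]
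By \eqref{e:shell} and the bound on $f$, on $G$ the difference $u_0^\La-u_0^{\nu_0}$ is $O(\nu_0^{-\eta})$ in both of these norms, for $\nu_0\le\La\le\infty$. So for large $\nu_0$, every point of $G$ satisfying \eqref{e:size} belongs to $\Om$.

On $\Om$, for $\la\ge\nu_0$, the number $\Pb_\la(\Om^c)$ is at most $\frac12$ and is $O(\la^{-j})$ for every $j$. The operators
\[\E^*_\la h=\E_\la(1_\Om h)/\Pb_\la(\Om)\]
are the conditional expectations for $\Pb(\,\cdot\mid\Om)$, and they are defined at every point of $\Om$. By Cauchy--Schwarz, for $h$ with values in a Hilbert space and for every $j$,
\begin{equation}\label{e:star}
\norm{\E_\la^*h-\E_\la h}\lesssim_j\la^{-j}(\E_\la\norm h^2)^{1/2}\quad\text{on }\Om .
\end{equation}

Until the end of Section~\ref{s:mean} we fix $\La\ge\nu_0$ and $\tau$, and assume that
\begin{equation}\label{e:hyp}
u_0^\La(\omega)\in\mathscr D_\tau\quad\text{for all }\omega\in\Om .
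\end{equation}
Let $u$ be the corresponding solution, and put $d_\la=(\E^*_{2\la}-\E_\la^*)u$. Note that $d_\la=0$ for $\la\ge\La$. All estimates below hold at every point of $\Om$.

\begin{lemma}\label{l:fluct}
For $\mu\ge\nu_0$ and $\kappa\le\mu^2$,
\[\norm{P_\kappa(u-\E_\mu^*u)}_{L^\infty L^\infty}\lesssim(\kappa/\mu)^{n/2}\mu^{-m-2\eta+\delta}.\]
\end{lemma}

\begin{proof}
On $\Om$ we have $u(t)=\Phi_t(u_0^\La)$. For $\La\le\mu^n$ and $t\in\mu^{-2n}\mathbb Z$, use \eqref{e:event} and \eqref{e:star}. For larger $\La$, note that $\norm{\Phi_t(u_0^\La)-\Phi_t(u_0^{\mu^n})}_{L^2}\lesssim\mu^{-2n}$ on $\Om$. For the other times, use $\norm{P_\kappa\p_tu}_{L^\infty}\lesssim\kappa$, which follows from \eqref{e:u}. Both errors are $O(\kappa^{n/2}\mu^{-2n})$, and $m+2\eta+\frac n2\le2n$.
\end{proof}

We will use the following form of Bessel's inequality. If $X,X'$ are random vectors in Hilbert spaces and $\E\ip{X',h}^2\le c_0^2\norm h^2$ for all $h$, then
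\begin{equation}\label{e:bessel}
\norm{\E(X\otimes X')}\le c_0(\E\norm X^2)^{1/2}.
\end{equation}
It follows by expanding $X$ in an orthonormal basis. The use of a Poincar\'e inequality to bound third moments in the next proof is familiar from convex geometry; compare~\cite{El}.

\begin{lemma}\label{l:moments}
Let $\la\ge\nu_0$, let $t\in[0,\tau]$ be $\B_\la$-measurable, and put $d=d_\la(t)$. Then for $1\le p<\infty$,
\begin{gather*}
(\E_\la^*|\ip{d,h}|^p)^{1/p}\lesssim_p\la^{-m-n/2}\norm h_{L^2},\\
\norm{\E_\la^*d^{\otimes2}}_{L^2(\Si^2)}\lesssim\la^{-2m-n/2},\qquad \norm{\E_\la^*d^{\otimes3}}_{L^2(\Si^3)}\lesssim\la^{-3m-n}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix the variables with $\la_j\le\la$. By \eqref{e:star} and $\Pb_\la(\Om)\ge\frac12$, we may replace $\E_\la^*$ by $\E_\la$, and $d$ by $X=(\E_{2\la}-\E_\la)\Phi_t(u_0^\La)$. This is a bounded function of $O(\la^n)$ Gaussian variables. It has mean zero and Lipschitz constant $c_0\lesssim\la^{-m-n/2}$. So \eqref{e:gauss} gives the first estimate, and also $\E_\la\norm X^2\lesssim\la^nc_0^2$. The second estimate follows from \eqref{e:bessel}.

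For a Hilbert--Schmidt operator $Z$, two applications of the Poincar\'e inequality give
\[{\rm Var}\ip{ZX,X}\le c_0^2\,\E_\la\norm{(Z+Z^*)X}^2\le4c_0^4\norm Z_{HS}^2 .\]
Apply \eqref{e:bessel} with $X'=X^{\otimes2}-\E_\la X^{\otimes2}$. As $X$ has mean zero, this bounds $\E_\la X^{\otimes3}$ by $C\la^{n/2}c_0^3$.
\end{proof}

\subsection{Estimate of the conditional means}\label{s:mean}

Let ${\rm M}(\beta,\theta)$ be the following statement: for all $\la\ge\nu_0$ and $\nu\ge\la^{1+\theta}$,
\begin{equation}\label{e:M}
\norm{P_\nu\E_\la^*u}_{L^\infty L^2}+\nu^{-(n-1)/2}\norm{P_\nu\E_\la^*u}_{L^2L^\infty}\lesssim\nu^{-\beta}.
\end{equation}
The key estimate of the paper is the following.

\begin{theorem}\label{t:mean}
If $\nu_0$ is large and \eqref{e:hyp} holds, then ${\rm M}(\beta_*,\delta)$ holds.
\end{theorem}

\begin{proof}
The statement ${\rm M}(2,0)$ follows from \eqref{e:boot}. Let $k_0=\lceil n/\eta\rceil$. We assume ${\rm M}(\beta,\theta)$, where $2\le\beta\le\beta_*$ and $\theta'=\theta+\delta/k_0\le\delta$, and we prove ${\rm M}(\min\{\beta+\eta,\beta_*\},\theta')$. The theorem follows after $k_0$ such steps.

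\emph{Step 1: martingale differences are close to linear waves.} For $\la\ge\nu_0$, let $\la^+$ be the least dyadic number which is at least $(2\la)^{1+\theta}$. Put
\[b_\la=S_{\la^+}\E_\la^*u,\qquad v_\la=u-b_\la=(1-S_{\la^+})u+S_{\la^+}(u-\E_\la^*u).\]
By \eqref{e:boot} and Lemma~\ref{l:fluct}, $v_\la$ satisfies \eqref{e:v} with $N=\la^+$ and $\ep=C\delta$. In particular $|b_\la|\le\frac12(r_2+r_*)$. The section $b_\la$ is a $\la^+$-background, with
\[K=1+\sum_\kappa\kappa^2\norm{P_\kappa b_\la}_{L^\infty}+\norm{\p_tb_\la}_{L^\infty}.\]
Here we use that, by \eqref{e:u}, $\p_tu$ is bounded in $L^2L^\infty$ and $a_1(x,u,\n u)$ is bounded in $L^\infty C^{1/2}$. Let $U_\la$ be its propagator, and take the intervals $I$ of Theorem~\ref{t:linear} with $\ep=\delta$. All these objects are $\B_\la$-measurable. Define
\[Y_\la(t)=U_\la(t,t_I)S_{\la^+}d_\la(t_I)\qquad(t\in I).\]
Then $Y_\la$ is $\B_{2\la}$-measurable and $\E_\la^*Y_\la=0$.

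Apply $\E^*_{2\la}-\E^*_\la$ to \eqref{e:duhamel} with $t_0=t_I$. The term $h_b$ drops out, and $v_\la$ becomes $d_\la$. Since $|I|\le1/\la$, \eqref{e:rem} gives
\[\norm{d_\la(t)-U_\la(t,t_I)d_\la(t_I)}_{H^{-1}_{\la^+}}\lessapprox\la^{3/2-2m}\le\la^{-\beta}.\]
By ${\rm M}(\beta,\theta)$, we have $\norm{(1-S_{\la^+})d_\la}_{L^\infty L^2}\lesssim\la^{-\beta}$. So $S_{\la^+}d_\la-Y_\la$ has norm $\lessapprox\la^{-\beta}$ in $H^{-1}_{\la^+}$. It is also bounded in every $H^j_{\la^+}$. Interpolation yields
\begin{equation}\label{e:dY}
\norm{d_\la-Y_\la}_{L^\infty L^2}\lessapprox\la^{-\beta}.
\end{equation}

Each component of $(\la^+)^{-j}\n^jY_\la(t,x)$ has the form $\ip{d_\la(t_I),h}$, where $h$ is $\B_\la$-measurable and $\norm h_{L^2}\lesssim(\la^+)^{n/2}$. Use Lemma~\ref{l:moments} for $j\le3$ and some $p>n/\delta$, integrate in $x$, and apply the Sobolev inequality. We obtain
\begin{equation}\label{e:Ysup}
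\big(\E_\la^*\norm{Y_\la(t)}^2_{C^2_{\la^+}}\big)^{1/2}\lessapprox\la^{-m}.
\end{equation}

\emph{Step 2: replacement in the nonlinearity.} Fix $\nu\ge\nu_0^{1+\theta'}$, and let $\mu$ be the largest dyadic number with $\mu^{1+\theta'}\le\nu$. Since $\E_\la^*=\E_\la^*\E_\mu^*$ for $\nu_0\le\la\le\mu$, it is enough to prove \eqref{e:M} for $\la=\mu$. Write $N=\mu^+$, $b=b_\mu$, $v=v_\mu$, $U=U_\mu$, and let $\Q$ be given by \eqref{e:Q} for this background. Put $Y=\sum_{\la\ge\mu}Y_\la$. We have
\[v=(1-S_N)\E_\mu^*u+\sum_{\la\ge\mu}d_\la .\]
So ${\rm M}(\beta,\theta)$ and \eqref{e:dY} give $\norm{v-Y}_{L^\infty L^2}\lessapprox\mu^{-\beta}$. By \eqref{e:v}, \eqref{e:Ysup} and $m\ge2+\al$, the quantity $\Theta$ of \eqref{e:Qlip} for the pair $v,Y$ satisfies $\E_\mu^*\int\Theta^2dt\lessapprox\mu^{-2\al}$. Hence
\begin{equation}\label{e:replace}
\norm{\E_\mu^*(\Q(v)-\Q(Y))}_{L^1H^{-2}_N}\lessapprox\mu^{-\beta-\al}.
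\end{equation}

\emph{Step 3: quadratic terms.} For $\la\ge\mu$, let $z_\la=(NY_\la,\n Y_\la)$ and $\rho_\la=\E_\la^*z_\la^2$. Up to constant factors of size at most $(\la^+)^2$, the restriction of $\rho_\la$ to $I$ is the expression in \eqref{e:two} with
\[\gamma=(S_{\la^+}\otimes S_{\la^+})\E_\la^*d_\la(t_I)^{\otimes2}.\]
Use Lemma~\ref{l:moments} and sum the squares over the intervals. This gives
\begin{equation}\label{e:rho}
\norm{\rho_\la}_{L^2H^1}\lessapprox\la^2\la^{(n+1)/2}\la^{-2m-n/2}=\la^{5/2-2m}.
\end{equation}
The $z_\la$ are martingale differences, so $\rho:=\E_\mu^*z(Y)^2=\sum_\la\E_\mu^*\rho_\la$. It follows that
\[\norm{(1-S_N)\rho}_{L^2L^2}\lessapprox\mu^{3/2-2m},\]
while $S_N\rho$ is bounded in every $L^2H^j_N$. Here $S_N$ is defined by the Laplacian of the relevant tensor bundle.

\emph{Step 4: cubic terms.} In the expansion of $\E_\mu^*z(Y)^3$, a term vanishes unless its largest index occurs at least twice. Up to the order of the factors, the remaining terms are $\E_\mu^*z_\la^3$ and $\E_\mu^*(\rho_\la z_\kappa)$ with $\mu\le\kappa<\la$.

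The operator which sends $d_\kappa(t_I)$ to $z_\kappa(t)$ has norm $\lessapprox\kappa$ from $L^2$ to $H^n_{\kappa^+}$. Apply \eqref{e:bessel} with $X=\rho_\la(t)\in H^1$ and $X'=z_\kappa(t)\in H^n_{\kappa^+}$. By Lemma~\ref{l:moments} we may take $c_0\lessapprox\kappa^{1-m-n/2}$. Then \eqref{e:trace} and \eqref{e:rho} give
\[\norm{\E_\kappa^*(\rho_\la z_\kappa)}_{L^2L^2}\lessapprox\kappa^{-m}\la^{5/2-2m}.\]

Estimate \eqref{e:two} remains true for $\gamma$ with values in a Hilbert space. Apply it in the first two variables of $\E_\la^*d_\la(t_I)^{\otimes3}$, after the cutoffs $S_{\la^+}$. In the third variable use the operator bound just stated, with $\kappa=\la$. By Lemma~\ref{l:moments},
\[\big\Vert\E_\la^*\big(z_\la^2(x)\otimes z_\la(y)\big)\big\Vert_{L^2(H^1\otimes H^n_{\la^+})}\lessapprox\la^3\la^{(n+1)/2}\la^{-3m-n}.\]
So \eqref{e:trace} gives $\norm{\E_\la^*z_\la^3}_{L^2L^2}\lessapprox\la^{5/2-3m}$. Summing over $\kappa,\la$ and using $m>2$, we find
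\[N\norm{\E_\mu^*z(Y)^3}_{L^2L^2}\lessapprox\mu^{7/2-3m}\le\mu^{3/2-2m}.\]

\emph{Step 5: conclusion.} The coefficients in \eqref{e:Q} are $\B_\mu$-measurable. Steps 2--4 and Lemma~\ref{l:compare} therefore give $\E_\mu^*(h_b+\Q(v)+\mathcal R)=h_1+h_2$, where
\[\norm{h_1}_{L^1H^j_N}\lesssim_j1\quad\text{for all }j,\qquad \norm{h_2}_{L^1H^{-2}_N}\lessapprox\mu^{-\beta-\al}+\mu^{3/2-2m}.\]
The random part of $\E_\mu u_0^\La$ is annihilated by $1-S_N$. So \eqref{e:star} and \eqref{e:rem} give
\[\norm{\E_\mu^*\tilde v(0)}_{L^2}\lessapprox\mu^{-2-\sigma}+\mu^{1-2m}.\]

We apply $P_\nu\E_\mu^*$ to \eqref{e:duhamel} with $t_0=0$, and estimate each term in the norm on the left of \eqref{e:M}. Note that $\mu^{\delta/k_0}\lesssim\nu/N\lessapprox1$. As $U$ is bounded on every $H^j_N$, the contribution of $h_1$ is smaller than any power of $1/\nu$. For the initial value and for $h_2$ we use Minkowski's inequality and
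\[\norm{P_\nu U(\cdot,t')h}_{L^\infty L^2}+\nu^{-(n-1)/2}\norm{P_\nu U(\cdot,t')h}_{L^2L^\infty}\lessapprox\norm h_{H^{-2}_N}.\]
To verify this, split $h$ at the frequency $\nu^{1+\delta}$. For the lower part use Theorem~\ref{t:linear} with the parameter $\nu^{1+\delta}$. The upper part is negligible, because $U$ is bounded on every $H^{-j}_\nu$.

By \eqref{e:rem} and Bernstein's inequality, replacing $\tilde v$ by $v$ costs $\lessapprox\mu^{3/2-2m}$. Finally $P_\nu b=0$ for large $\nu_0$, so $P_\nu\E_\mu^*v=P_\nu\E_\mu^*u$. In view of \eqref{e:exp}, the left side of \eqref{e:M} is
\[\lessapprox\mu^{-\beta-\al}+\mu^{-\beta_*-\eta}.\]
Since $\al>2\eta$ and $C\delta<\eta$, the induction step is complete.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Given a small $T$, let $\nu_0$ be the largest dyadic number with $T\le\nu_0^{-4(m+2)}$. By \eqref{e:prob}, $\Pb(G)\ge1-\exp(-T^{-c})$ for suitable $c$ and $T\le T_0$. It suffices to prove (1)--(3) on $\Om$.

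Fix $\La\ge\nu_0$ and suppose that \eqref{e:hyp} holds for some $\tau\le T$. This is the case for $\tau=0$. For $\nu>\nu_0^2$, let $\mu$ be the largest dyadic number with $\mu^{1+\delta}\le\nu$. Lemma~\ref{l:fluct} gives $\norm{P_\nu(u-\E_\mu^*u)}_\nu\lesssim\nu^{-\eta}$. Theorem~\ref{t:mean} and Bernstein's inequality give the same bound for $P_\nu\E_\mu^*u$, because
\[\beta_*-\frac{n-1}2=2+\al+\eta,\qquad \beta_*-\frac n4=m+\eta .\]
Thus
\begin{equation}\label{e:gain}
\norm{P_\nu u}_\nu\lesssim\nu^{-\eta}\qquad(\nu>\nu_0^2).
\end{equation}
For $\nu\le\nu_0^2$, the bound $\norm{P_\nu\p_tu}_{L^\infty}\lesssim\nu$ gives
\[\norm{P_\nu u}_\nu\le R_1+C\big(\nu_0^{-\eta}+\nu^{m+1}T+\nu^3T^{1/2}\big).\]
Also $|u|\le r_1+C(\nu_0^{-\eta}+T^{1/2})$, since $\p_tu$ is bounded in $L^2L^\infty$. If $T_0$ is small, we conclude that on all of $\Om$,
\[[u]_\tau\le M-1,\qquad |u|\le\tfrac12(r_1+r_2).\]
For fixed $\La$, the data $u_0^\La(\omega)$, $\omega\in\Om$, form a bounded subset of $C^\infty$. By Lemma~\ref{l:cont}, \eqref{e:hyp} therefore persists for a further time which does not depend on $\tau$. After finitely many steps it holds for $\tau=T$.

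We have obtained smooth solutions $u^\La$ on $[0,T]$, for all $\La\ge\nu_0$ and $\omega\in\Om$, which satisfy \eqref{e:boot} and \eqref{e:gain} uniformly. By Lemma~\ref{l:lip} they form a Cauchy sequence in $C([0,T];L^2)$. By \eqref{e:gain} they converge in $C([0,T];W^{m,4})\cap L^2(0,T;C^{2+\al})$. The limit solves \eqref{e:u} and has the initial value $u_0$. Uniqueness follows from Lemma~\ref{l:lip}. This proves (1) and (2).

If $u_0$ is smooth, the smooth solution agrees with $u$ as long as both exist. By Lemma~\ref{l:cont} it exists on $[0,T]$, which proves (3).

Finally, \eqref{e:shell} holds almost surely for all large $\mu$, and $f\in W^{m,4}$. So $u_0\in W^{m,4}$ almost surely. Let $T\to0$, and then let $r\to r_*$ and $R\to\infty$ along sequences. This gives the last assertion. Theorem~\ref{t:surface} is the case $n=2$, $f=0$.
\end{proof}

\end{document}
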